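\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\brho}{\boldsymbol{\rho}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\df}{def}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\rb}[1]{\left( #1 \right)}
\newcommand{\bx}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
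\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\begin{document}
\title[A prime number theorem for context-free languages]{Unambiguous context-free languages satisfy a prime number theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sets of integers whose expansions in a given base form a context-free language. For unambiguous languages, and hence for all deterministic pushdown automata, we prove M\"obius orthogonality and a prime number theorem. We save a power of $x$ that depends neither on the language nor on the base. The results therefore apply to sparse sets, including all automatic sets of dimension sufficiently close to $1$. We also show that an arbitrary context-free set of dimension close to $1$ contains infinitely many primes unless there is a congruence obstruction.
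\end{abstract}
\maketitle

\section{Introduction}

The M\"obius randomness principle predicts that a sequence given by a simple rule does not correlate with the M\"obius function $\mu$. Sarnak~\cite{Sarnak} measures simplicity by entropy. One can also measure it by the machine needed to compute the $n$-th term from the digits of $n$, as in~\cite{Green}. Usually it is harder to prove the matching prime number theorem, that is, to determine the distribution of the sequence along the primes. The following is known for the lowest level of the Chomsky hierarchy, the finite automata.
\begin{itemize}
\item Sets of positive density:
 \begin{itemize}
 \item Mauduit and Rivat treated the sum of digits and the Rudin--Shapiro sequence~\cite{MR1,MR2}.
 \item M\"ullner~\cite{Mullner} proved the Sarnak conjecture for all automatic sequences, and a prime number theorem for a large class of them.
 \item Adamczewski, Drmota and M\"ullner~\cite{ADM} showed that every automatic sequence has logarithmic densities along the primes.
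 \item M\"ullner and Shubin~\cite{MS} recently treated intersections of such sets in coprime bases.
 \end{itemize}
\item Sets with $O(x^{1-c})$ elements up to $x$:
 \begin{itemize}
 \item Maynard~\cite{May1,May2} found infinitely many primes missing a given decimal digit, and asymptotic formulas for missing digits in large bases. His method needs a small $L^1$-norm of the Fourier transform, which a general automatic set does not have.
 \end{itemize}
\end{itemize}

The next level of the hierarchy consists of the context-free languages, which are recognized by automata with an unbounded stack. Hartmanis and Shank~\cite{HS} and Sch\"utzenberger~\cite{Schu} proved in 1968 that no infinite set of primes is context-free. The arithmetic of sets defined by automata with infinitely many states was taken up by Mauduit~\cite{Mauduit}; see also~\cite{CLG,ACL}. Primes have been counted in particular sets of this kind, such as the integers with equally many binary zeros and ones~\cite{DMR}. We know of no general result.

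In this paper we treat this level, for dense and sparse sets together. For $A\subseteq\N$ we write
\[
A(x)=\abs{A\cap[1,x]},\qquad A_W=\{n\in A:(n,W)=1\},\qquad \dim A=\limsup_{x\to\infty}\frac{\log A(x)}{\log x}.
\]
There is an \emph{absolute} constant $\eta>0$ for which Theorems~\ref{th:mobius}, \ref{th:prime} and~\ref{th:dim} hold in every base $k\ge2$.

\begin{theorem}\label{th:mobius}
Let $A$ be an unambiguous context-free set. Then
\[
\sum_{n\le x,\ n\in A}\mu(n)\ll_A x^{1-\eta}.
\]
In particular, $\sum_{n\le x}\mu(n)a_n\ll x^{1-\eta}$ for every complex sequence $(a_n)$ generated by a deterministic pushdown automaton.
\end{theorem}

The second theorem says that only finitely many congruences influence the number of primes in such a set.

\begin{theorem}\label{th:prime}
Let $A$ be an unambiguous context-free set. There is a positive integer $W$ such that
\[
\sum_{n\le x,\ n\in A}\Lambda(n)=\frac{W}{\varphi(W)}A_W(x)\rb{1+O_A\big((\log x)^{-1/4}\big)}+O_A(x^{1-\eta}).
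\]
\end{theorem}

This is an asymptotic formula as soon as $A_W(x)\ge x^{1-\eta+\eps}$. To our knowledge it is new for sparse sets even when $A$ is automatic. For dense sets it extends the theorem of~\cite{ADM} on primes to pushdown automata.

\begin{corollary}\label{co:log}
For every unambiguous context-free set $A$ the limit
\[
\lim_{x\to\infty}\frac1{\log x}\sum_{p\le x,\ p\in A}\frac{\log p}{p}
\]
exists.
\end{corollary}

For ambiguous grammars we do not obtain an asymptotic formula, but we do determine the exponent. Let $\mathcal P$ be the set of primes.

\begin{theorem}\label{th:dim}
Let $A$ be any context-free set, and suppose that $\delta:=\inf_{W\ge1}\dim A_W>1-\eta$. Then $\dim(A\cap\mathcal P)=\delta$. In particular, $A$ contains infinitely many primes.
\end{theorem}

\begin{remark}
The proofs use the recently established zero-free half-plane for Dirichlet $L$-functions (Theorem~\ref{th:qrh} below). Some input of this kind is necessary, because Theorem~\ref{th:mobius} for residue classes implies such a half-plane. Our value of $\eta$ is extremely small, and we do not recover Maynard's theorem in base $10$. Theorem~\ref{th:mobius} concerns the sequence itself, and we make no claim about its orbit closure.
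\end{remark}

\begin{example}
Let $A$ consist of the integers with binary expansion $w1$, where $w$ is a balanced string of brackets, with $1$ opening and $0$ closing. The number of such $w$ of length $2m$ is the Catalan number $C_m$. Cut $w$ into pieces of length $4$. For all but an exponentially small proportion of the $w$, at least $m/100$ pieces equal $1010$ or $1100$. Exchanging these two patterns keeps $w$ balanced and changes the integer by a power of $2$. Hence $A$ is equidistributed to every odd modulus, and Theorem~\ref{th:prime} gives
\[
\abs{\{p\in A\cap\mathcal P:2^{2m}<p<2^{2m+1}\}}\sim\frac{C_m}{m\log2}.
\]
\end{example}

\begin{example}
Let $A$ be the automatic set of integers without $r$ consecutive binary ones, where $r\ge2$. Appending a suitable word of bounded length with isolated ones makes an element of $A$ coprime to a given $W$, so $A_W(x)\gg_W A(x)$. The dimension of $A$ is smaller than $1$ and tends to $1$ as $r\to\infty$. For large $r$ we thus get an asymptotic formula for the primes in $A$.
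\end{example}

The method of~\cite{MR2,Mullner} rests on a carry property, by which the high digits cancel when two nearby integers are compared. A stack destroys this property, since it can compare each low digit with a high one. Our substitute, proved in Section~\ref{sec:products}, is that a context-free set is a union of few sets in which the digits interact only in noncrossing pairs of short blocks. In Section~\ref{sec:reduction} we reduce the theorems to two estimates. The first, proved in Section~\ref{sec:bilinear}, bounds a bilinear sum over such a set by a Gowers norm of one \emph{coefficient sequence}. It requires no cancellation from the set, which is why $\eta$ is absolute. The second is a bound for the Gowers norms of $\mu$, and is proved in Section~\ref{sec:technical}.

\subsection{Definitions}
We fix a base $k\ge2$ and let $(n)_k$ be the expansion of $n$ without leading zeros. A set $A\subseteq\N$ is \emph{context-free} if $\{(n)_k:n\in A\}$ is generated by a context-free grammar. It is \emph{unambiguous} if the grammar can be chosen so that no word has two derivation trees. We use the following standard facts~\cite{Harrison}. Unambiguity is preserved by passing to Chomsky normal form, by reversal, and by intersection with a regular language. Moreover, deterministic context-free languages are unambiguous. So if a deterministic pushdown automaton computes $a_n$ from $(n)_k$, read in either direction, then the finitely many level sets of $(a_n)$ are unambiguous.

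We put $\e(x)=\exp(2\pi ix)$ and write $\norm{x}$ for the distance from $x$ to $\Z$. A sum $\sum_a^*$ runs over the reduced residues modulo $q$, and $c_q(n)=\sum_a^*\e(an/q)$. Thus
\begin{equation}\label{eq:ram}
\ind_{m\mid n}=\frac1m\sum_{q\mid m}c_q(n).
\end{equation}
The restrictions of $f$ to $n\le V$ and $n>V$ are $f_{\le V}$ and $f_{>V}$, and $\mu(0)=\Lambda(0)=0$. The number $\eps>0$ is arbitrarily small. Implied constants may depend on $\eps$, on $k$, on the grammar and on the fixed parameters $\ell,\gamma,s,D$ below. Exponents depend only on the quantities stated.

Let $\cC$ be complex conjugation, $\Delta_yf(x)=f(x)\overline{f(x+y)}$ and $\Delta_{\by}=\Delta_{y_1}\cdots\Delta_{y_s}$. For $f$ supported on $[1,M]$ and $s\ge2$, the Gowers norm is given by
\[
\norm{f}_{U^s[M]}^{2^s}=M^{-s-1}\sum_{x\in\Z}\sum_{\by\in\Z^s}\Delta_{\by}f(x).
\]
It is unchanged when $f$ is multiplied by $\e(\theta x)$. For a prime $p\in[5M,10M]$ it is comparable to the usual $U^s$-norm on $\Z/p\Z$. We use the basic inequalities for these norms freely~\cite{Gowers,TV}. One of them is the \emph{box inequality}. Let $\bt=(t_1,\dots,t_s)$ have independent random coordinates, and let $b_i$ be a $1$-bounded function that does not depend on $t_i$. Then
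\begin{equation}\label{eq:box}
\Big|\E F(\bt)\prod_{i\le s}b_i(\bt)\Big|^{2^s}\le\E\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}F(t_1^{\omega_1},\dots,t_s^{\omega_s}),
\end{equation}
where $\bt^0,\bt^1$ are independent copies of $\bt$.

The only deep result we need is the following.

\begin{theorem}[OpenAI~\cite{OAI1,OAI2}; see also~\cite{Liu}]\label{th:qrh}
No Dirichlet $L$-function has a zero in the half-plane $\operatorname{Re}s>11/12$.
\end{theorem}

It follows that for every sufficiently small absolute constant $c_0\in(0,1/2]$, all $y>0$ and all $r\in\N$,
\begin{gather}
\sup_{\theta}\Big|\sum_{m\le y}\mu(m)\e(\theta m)\Big|\ll y^{1-c_0},\label{eq:BH}\\
\sum_{\substack{m\le y\\(m,r)=1}}\frac{\mu(m)}m\ll r^\eps y^{-c_0},\qquad
\sum_{\substack{m\le y\\(m,r)=1}}\frac{\mu(m)\log m}m=-\frac r{\varphi(r)}+O(r^\eps y^{-c_0}).\label{eq:perron}
\end{gather}
The deduction of \eqref{eq:BH} from a zero-free half-plane is due to Baker and Harman~\cite{BH}. For \eqref{eq:perron}, apply Perron's formula to $\zeta(s)^{-1}\prod_{p\mid r}(1-p^{-s})^{-1}$ and sum by parts.

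\section{Noncrossing products}\label{sec:products}

Let $\ell$ be a fixed positive integer, let $L$ be a large multiple of $\ell$, and put $X=k^L$. The digit positions $0,\dots,L-1$ are divided into the \emph{cells} $[i\ell,(i+1)\ell)$.

\begin{definition}
An \emph{$\ell$-product} is a sumset $R=\sum_PR_P\subseteq[0,X)$ of the following form. The \emph{parts} $P$ form a partition of the positions, and $R_P$ is a nonempty set of nonnegative integers whose nonzero digits lie in $P$. Every part meets at most two cells. No two parts cross: there are no $t_1<t_2<t_3<t_4$ with $t_1,t_3$ in one part and $t_2,t_4$ in another.
\end{definition}

\subsection{From a grammar to products}
Cutting derivation trees into small pieces is a classical device, which goes back to~\cite{LSH}. We need a canonical cut, so that an unambiguous grammar gives a disjoint union.

\begin{lemma}\label{le:grammar}
Let $A$ be context-free and $\eps>0$. There is an $\ell$ with the following property. Let $x$ be large, and let $L$ be the least multiple of $\ell$ with $X=k^L>x$. Then $A\cap[1,x]$ is a union of at most $X^\eps$ $\ell$-products. If $A$ is unambiguous, the union can be taken disjoint.
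\end{lemma}

\begin{proof}
Allow arbitrarily many leading zeros, which preserves unambiguity, and take a grammar in Chomsky normal form. Put $J=L/\ell$ and consider a derivation tree of a word of length $L$. Every node is labelled by a nonterminal and spans an interval of positions. Its \emph{type} is the pair $i\le j$ of cells that contain the ends of this span. We call the node \emph{long} if $i<j$, and \emph{short} otherwise.

Two spans are nested or disjoint. So there are no types $(i,j)$ and $(i',j')$ with $i<i'<j<j'$. The long types thus form an outerplanar graph on $J$ vertices, and there are at most $2J$ of them. The nodes of a given long type $(i,j)$ form a path in the tree, with a top and a bottom node. A child that leaves this path above the bottom node lies within cell $i$ or within cell $j$. In particular, the top of every path is the root or a child of a bottom node.

Mark the root, the bottom nodes and the children of the bottom nodes. The \emph{skeleton} of the tree is the set of spans and labels of these at most $7J$ nodes. It is determined by a labelled bracket word and a nondecreasing sequence of endpoints, each of length at most $14J$. So the number of skeletons is at most
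\[
C^J\binom{L+14J}{14J}\le\exp\rb{C'L\frac{\log2\ell}{\ell}},
\]
where $C,C'$ depend only on the grammar. This is at most $X^{\eps/2}$ if $\ell$ is large.

A skeleton defines a partition of the positions. The parts are the spans of the short marked nodes and, for each path, the span of the top minus the span of the bottom, if this is nonempty. Every part meets at most two cells, and parts do not cross. For a short marked node, let $R_P$ correspond to the words of the right length that can be derived from its label. For a path with top label $S$ and bottom label $T$, let $R_P$ correspond to the pairs $(w,w')$ of the right lengths with $S\Rightarrow^*wTw'$. Such derivations can be chosen independently and glued together, and the resulting tree has the given skeleton. Hence the words that have a tree with this skeleton form the $\ell$-product $\sum_PR_P$. For an unambiguous grammar, different skeletons give disjoint products.

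Finally, $[0,x]\cap\Z$ is a disjoint union of $O(L)$ sets, each defined by prescribing some leading digits. The intersection of such a set with an $\ell$-product is empty or an $\ell$-product.
\end{proof}

\subsection{Products in residue classes}
For a finite set $R$ we write $\widehat R(\theta)=\abs{R}^{-1}\sum_{n\in R}\e(\theta n)$. An $\ell$-product satisfies $\widehat R=\prod_P\widehat{R_P}$.

\begin{lemma}\label{le:fourier}
Let $R$ be an $\ell$-product with $\abs R\ge X^{99/100}$.
\begin{enumerate}[(i)]
\item For $1\le Q\le X^{1/50}$ and all real $\theta$,
\[
\sum_{q\le Q,\ (q,k)=1}\ \sideset{}{^*}\sum_a\big|\widehat R(\theta+a/q)\big|\ll Q^{1/5}.
\]
\item If $(a,q)=1$ and $q$ has a prime factor larger than $k^\ell$, then $|\widehat R(a/q)|\le\exp(-cL/q^2)$, where $c=c(k,\ell)>0$.
\item If $R_W\ne\emptyset$, then $\abs{R_W}\gg_W\abs R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\df P=\abs P-\log_k\abs{R_P}\ge0$. Then $\sum_P\df P\le L/100$.

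(i) Let $\lambda$ be the least positive multiple of $\ell$ with $k^\lambda\ge Q^2$, so that $\lambda\le L/20$. For each interval $I=[i\lambda,(i+1)\lambda)\subseteq[0,L)$, let $R^I$ and $\df I$ be the sums of $R_P$ and of $\df P$ over the parts that meet $I$. A part meets at most two intervals, so $\sum_I\df I\le L/50$. Hence at least $\lfloor L/\lambda\rfloor-L/(5\lambda)\ge4$ intervals satisfy $\df I\le\lambda/10$. Take four of them, $I_1<I_2<I_3<I_4$. Since parts do not cross, one of the pairs $(I_1,I_3)$ and $(I_2,I_4)$ is not met by a common part. For this pair $(I,I')$ we have $|\widehat R|\le|\widehat{R^I}|\,|\widehat{R^{I'}}|$.

Split $R^I$ into classes $S$ according to the digits outside $I$. There are at most $|R^I|k^{\df I-\lambda}$ classes. The points $k^{i\lambda}(\theta+a/q)$ are $Q^{-2}$-spaced modulo $1$, because $(q,k)=1$. By convexity and the large sieve,
\[
\sum_q\sideset{}{^*}\sum_a\big|\widehat{R^I}(\theta+a/q)\big|^2\le\sum_S\frac{\abs S}{|R^I|}\cdot\frac{k^\lambda+Q^2}{\abs S}\le2k^{\df I}\ll Q^{1/5}.
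\]
The same holds for $I'$, and (i) follows from the Cauchy--Schwarz inequality.

(ii) The parts with $\df P\ge\abs P/2$ cover at most $L/50$ positions. So at least $L/(4\ell)$ parts satisfy $\abs{R_P}>k^{\abs P/2}$. For such a part, two elements of $R_P$ differ within a single cell only, by the pigeonhole principle. Their difference is $bk^u$ with $0<b<k^\ell$, and $\norm{bk^ua/q}\ge1/q$. As $\abs{R_P}\le k^{2\ell}$, this gives $1-|\widehat{R_P}(a/q)|\gg q^{-2}$.

(iii) Fix $n_0=\sum_Pn_P\in R_W$. For $n$ uniform in $R$, the residue of $n-n_0$ modulo $W$ is a sum of independent variables, one for each part. Their laws $\pi$ satisfy $\pi(0)>0$ and lie in a finite set that depends only on $k,\ell,W$. For each such law, the convolution powers converge to the uniform measure on a subgroup, so $\inf_m\pi^{*m}(0)>0$. Grouping equal laws shows that $n\equiv n_0\bmod W$ has probability $\gg_W1$.
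\end{proof}

\section{Reduction of the main theorems}\label{sec:reduction}

The following two propositions are proved in Sections~\ref{sec:bilinear} and~\ref{sec:technical}. For $d\mid k$ we put
\[
\cN=\cN(N,d)=\{n\in[N,2N):d\mid n,\ (n/d,k)=1\}.
\]

\begin{proposition}\label{pr:bilinear}
Let $0<\gamma<1/2$. There are $D\ge2$ and $c>0$, depending only on $\gamma$, with the following property. Let $R\subseteq[0,X)$ be an $\ell$-product, let $MN=X$ with $M,N\ge X^\gamma$, and let $U\le X^c$ be a positive integer. Then every $1$-bounded function $a$ supported on $[1,M]$ satisfies
\[
\sum_{n\in\cN}\Big|\sum_ma(m)\ind_R(mn)\Big|\ll X^{1+\eps}\rb{U^{-1}+U^{12}\norm{a}_{U^D[M]}}^c.
\]
\end{proposition}

\begin{proposition}\label{pr:gowers}
For every $s\ge2$ there is $c(s)>0$ such that $\norm{\mu\ind_I}_{U^s[X]}\ll X^{-c(s)}$ for all $X\ge1$ and all intervals $I\subseteq[1,X]$.
\end{proposition}

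\subsection{Primes in a product}
We first estimate the coefficients that occur in the sums of type~I.

\begin{lemma}\label{le:coeff}
Let $\chi$ be the principal character to a fixed modulus $r$. Let $V\le X$, $q\le V^2$, $(q,r)=1$ and $b(m')\ll\log X$. Then each of
\[
\sum_{\substack{m\le V\\q\mid m}}\frac{\mu\chi(m)}m,\qquad
\sum_{\substack{m\le V\\q\mid m}}\frac{\mu\chi(m)\log m}m+\frac r{\varphi(r)}\frac{\mu(q)}{\varphi(q)},\qquad
\sum_{\substack{m,m'\le V\\q\mid mm'}}\frac{\mu\chi(m)b(m')}{mm'}
\]
is $O(X^\eps E_q)$, where $E_q=q^{-1}(q/V)^{c_0}$.
\end{lemma}

\begin{proof}
For the first two, write $m=qm_1$ and apply \eqref{eq:perron} with modulus $qr$ and $y=V/q$. For the third, fix $m'$ and use the first bound with $q/(q,m')$ in place of $q$. Then note that $\sum_{m'\le V}(q,m')/m'\ll X^\eps$.
\end{proof}

\begin{proposition}\label{pr:product}
There is an absolute constant $\eta\in(0,1/400)$ such that every $\ell$-product $R\subseteq[0,X)$ satisfies, with $W=\prod_{p\le k^\ell}p$,
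\[
\sum_{n\in R}\mu(n)\ll X^{1-2\eta},\qquad
\sum_{n\in R}\Lambda(n)=\frac W{\varphi(W)}\abs{R_W}\rb{1+O(L^{-1/4})}+O(X^{1-2\eta}).
\]
\end{proposition}

\begin{proof}
We may assume that $\abs R\ge X^{99/100}$. Let $V=X^{1/100}$ and let $\chi$ be the principal character modulo $k$. We use Vaughan's identities
\begin{align}
\Lambda&=\Lambda_{\le V}+(\mu_{\le V}*\log-\mu_{\le V}*\Lambda_{\le V}*1)+\mu_{>V}*(\Lambda_{>V}*1),\label{eq:V1}\\
\mu&=2\mu_{\le V}-\mu_{\le V}*\mu_{\le V}*1+\mu_{>V}*(\mu_{>V}*1),\label{eq:V2}
\end{align}
multiplied by $\chi$. We insert them into
\[
\sum_{n\in R}\Lambda(n)=\sum_{n\in R}\Lambda\chi(n)+O(L),\qquad
\sum_{n\in R}\mu(n)=\sum_{d\mid k}\mu(d)\sum_{n\in R,\ d\mid n}\mu\chi(n/d).
\]
The first terms of \eqref{eq:V1} and \eqref{eq:V2} contribute $O(V)$.

The last terms contribute at most $X^\eps$ times the largest of the sums in Proposition~\ref{pr:bilinear}, with $\gamma=1/100$ and $a=\mu\chi\ind_{(V,M]}$. Since $\chi$ is a combination of $k$ additive characters, Proposition~\ref{pr:gowers} gives $\norm a_{U^D[M]}\ll X^{-c(D)/100}$. Taking for $U$ a small power of $X$, we see that these terms are $O(X^{1-c'})$ with an absolute $c'>0$.

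By \eqref{eq:ram} and Lemma~\ref{le:coeff}, the middle term of \eqref{eq:V1}, multiplied by $\chi$, equals
\begin{equation}\label{eq:typeI}
\chi(n)\sum_{q\le V^2,\ (q,k)=1}\rb{\frac k{\varphi(k)}\frac{\mu(q)}{\varphi(q)}+\alpha_q\log n+\beta_q}c_q(n),\qquad\alpha_q,\beta_q\ll X^\eps E_q.
\end{equation}
In the same way, the middle term of \eqref{eq:V2} at $n/d$ gives $\ind_{d\mid n}\chi(n/d)\sum_q\beta'_qc_q(n)$ with $\beta'_q\ll X^\eps E_q$. On $[1,X)$, each of the weights $\chi(n)$, $\chi(n)\log n$ and $\ind_{d\mid n}\chi(n/d)$ is an integral of $\e(\theta n)$ against a measure of total variation $O(L^2)$. So by Lemma~\ref{le:fourier}(i), the coefficients $\alpha_q,\beta_q,\beta_q'$ contribute
\[
\ll X^{1+\eps}V^{-c_0}\sum_{j\ge0}2^{j(1/5-1+c_0)}\ll X^{1+\eps}V^{-c_0}.
\]
This proves the estimate for $\mu$.

It remains to sum the first term of \eqref{eq:typeI} over $R$. The moduli $q\mid W$ give
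\[
\frac k{\varphi(k)}\sum_{n\in R}\chi(n)\prod_{p\mid W,\ p\nmid k}\rb{1-\frac{c_p(n)}{p-1}}=\frac W{\varphi(W)}\abs{R_W}.
\]
Every other squarefree $q$ has a prime factor larger than $k^\ell$, and so has the reduced denominator of $a/q+j/k$ for any $j$. Expand $\chi$ into additive characters. By Lemma~\ref{le:fourier}(ii), those $q$ with $q\le L^{1/3}$ contribute $O(\abs R/L)$. By Lemma~\ref{le:fourier}(i), the larger ones contribute $O(\abs RL^{-4/15+\eps})$. Both bounds are $O(\abs RL^{-1/4})$. If $R_W\neq\emptyset$, then $\abs R\ll\abs{R_W}$ by Lemma~\ref{le:fourier}(iii), and we are done. If $R_W=\emptyset$, then $\sum_{n\in R}\Lambda(n)\ll L$ and the claim is trivial.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorems~\ref{th:mobius} and~\ref{th:prime}]
Apply Lemma~\ref{le:grammar} with $\eps=\eta$, and sum Proposition~\ref{pr:product} over the disjoint products. This is possible because $\eta$ does not depend on $\ell$. Note that $X\asymp x$.
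\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dim}]
All but finitely many primes are coprime to a given $W$, so $\dim(A\cap\mathcal P)\le\delta$. Let $\eps>0$ satisfy $\delta-2\eps>1-\eta$. Take $\ell$ from Lemma~\ref{le:grammar} and $W$ from Proposition~\ref{pr:product}. There are arbitrarily large $x$ with $A_W(x)\ge x^{\delta-\eps}$. For these, some $\ell$-product $R\subseteq A\cap[1,x]$ has $\abs{R_W}\gg x^{\delta-2\eps}$. By Proposition~\ref{pr:product}, it contains $\gg x^{\delta-2\eps}/\log x$ primes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:log}]
By Theorem~\ref{th:prime} and partial summation, it suffices to show that $A_W$ has a logarithmic density. Let $u$ be an integer with $r$ digits, and let $a_j(u)$ count the elements of $A_W$ with $j$ digits that begin with $(u)_k$. These elements, over all $j$, form an unambiguous set. By the Chomsky--Sch\"utzenberger theorem~\cite{CS}, the function $(1-z)\sum_ja_j(u)k^{-j}z^j$ is algebraic. It is bounded on $(0,1)$, so it has a limit as $z\to1$. By the Hardy--Littlewood Tauberian theorem, $a_j(u)k^{-j}$ has a Ces\`aro limit. Now
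\[
\sum_{n<k^m,\ n\in A_W}\frac1n=\rb{1+O(k^{-r})}\sum_{k^{r-1}\le u<k^r}\frac{k^r}u\sum_{j\le m}\frac{a_j(u)}{k^j}+O_r(1).
\]
We divide by $m$, let $m\to\infty$, and then let $r\to\infty$.
\end{proof}

\section{A general bilinear estimate}\label{sec:bilinear}

In this section we prove Proposition~\ref{pr:bilinear}. We write $\ind_R$ as a product of boundedly many factors, each depending on few digits. For fixed $n$ we remove each factor by shifts of $m$ that leave the relevant digits of $mn$ unchanged. This resembles the way Spiegelhofer~\cite{Spi} cuts out digits; see also~\cite{MS}. We remove all the digits, however, and what remains is a box norm of $a$ whose directions depend on $n$. The average over $n$ then turns it into a Gowers norm.

We may assume that $X$ and $U$ are large. Fix a prime $p\in[5M,10M]$ and put $G=\Z/p\Z$. Measures on $\Z$ are also regarded as measures on $G$.

\subsection{Box norms}
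Let $\brho=(\rho_1,\dots,\rho_s)$ be a list of probability measures on $G$. We write $\by\sim\brho$ if the $y_i$ are independent and $y_i$ is the difference of two independent samples of $\rho_i$. For $f:G\to\mathbb C$ put
\[
\bx f_{\brho}=\E_{x\in G}\E_{\by\sim\brho}\Delta_{\by}f(x).
\]
This does not depend on the order of the list, and
\begin{equation}\label{eq:spectral}
\bx f_{\brho,\brho'}=\E_{\by\sim\brho'}\bx{\Delta_{\by}f}_{\brho},\qquad
\bx f_{\nu,\brho}=\E_{\by\sim\brho}\sum_\xi\big|\widehat{\Delta_{\by}f}(\xi)\big|^2\abs{\widehat\nu(\xi)}^2\ge0.
\end{equation}
Here $\xi\in\frac1p\Z/\Z$, $\widehat f(\xi)=\E_xf(x)\e(\xi x)$ and $\widehat\nu(\xi)=\sum_h\nu(h)\e(\xi h)$.

Concatenation of box norms is due to Tao and Ziegler~\cite{TZ}. The next lemma is the basic step in the quantitative version of Kravitz, Kuca and Leng~\cite{KKL}, which Green and Sawhney~\cite{GS} extended to measures. We include the short proof.

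\begin{lemma}\label{le:concat}
Let $(\nu,\brho)$ be a random list, where $\brho$ has length $s\ge1$, and let $(\nu',\brho')$ be an independent copy. For $1$-bounded $f$,
\[
\rb{\E\bx f_{\nu,\brho}}^{2\cdot4^s}\le\E\bx f_{\nu*\nu',\brho,\brho'}.
\]
\end{lemma}

\begin{proof}
Remove the factor $f(x)$ by the Cauchy--Schwarz inequality in $x$. This bounds $(\E\bx f_{\nu,\brho})^2$ by the mean of
\[
\overline{f(x+h)}f(x+h')\prod_{\omega\ne0}\cC^{|\omega|}\Delta_hf(x+\omega\cdot\by)\prod_{\omega\ne0}\cC^{|\omega|+1}\Delta_{h'}f(x+\omega\cdot\by'),
\]
where $(h,\by,h',\by')\sim(\nu,\brho,\nu',\brho')$. For fixed lists and fixed $h,h'$, the mean over $x,\by,\by'$ is a Gowers inner product of dimension $2s$ of $1$-bounded functions. By the Gowers--Cauchy--Schwarz inequality, its $4^s$-th power is at most $\bx{\Delta_{h-h'}f}_{\brho,\brho'}$ in absolute value. Since $h-h'\sim\nu*\nu'$, the lemma follows from H\"older's inequality.
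\end{proof}

\subsection{Shifts that preserve digits}
Let $J=\lceil100/\gamma\rceil$ and assume that $U\le X^{1/(100J)}$. Let $b$ and $g$ be the least multiples of $\ell$ with $b\ge L/J$ and $k^g\ge U^4$, and put $Y=k^{3b}$. Then
\[
M,N\ge Y^{20},\qquad k^{3g}\ll U^{12}\le Y^{1/25}.
\]
Cut $[0,L)$ at the multiples of $b$ and at $g,2g,3g,L-3g,L-2g,L-g$. This gives at most $J+6$ \emph{blocks}. Each is a union of cells and has length at most $b$. Therefore
\[
\ind_R=F_1\cdots F_s,\qquad s\le(J+6)^2,
\]
where $F_i:\Z\to\{0,1\}$ vanishes outside $[0,X)$ and, on $[0,X)$, depends only on the digits in two blocks.

Fix one factor $F$, with blocks $[u_1,v_1)$ and $[u_2,v_2)$. Define
\[
\Theta=\Big\{\frac{a_1}{k^{v_1}}+\frac{a_2}{k^{v_2}}:a_i\in\Z,\ \abs{a_i}\le U^2k^{v_i-u_i}\Big\},
\]
so that $\abs\Theta\le Y$. Call an interval of positions \emph{free} if it meets neither block. From the definition of $\Theta$,
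\begin{equation}\label{eq:free}
\norm{k^t\theta}\le2U^2k^{t-t'}\qquad\text{if $\theta\in\Theta$ and $[t,t')$ is free.}
\end{equation}

\begin{lemma}\label{le:nu}
There are probability measures $\nu_n$ on $\Z$, for $n\in\cN$, with the following properties.
\begin{enumerate}[(i)]
\item If $\widehat{\nu_n}(\xi)\ne0$, then $\norm{\xi-n\theta}\le U^2/M$ for some $\theta\in\Theta$.
\item We have $\nu_n(\{\abs h>M\})\ll1/U$ and
\[
\sum_{n\in\cN}\sum_{1\le m\le M}\sum_h\nu_n(h)\abs{F(mn)-F((m-h)n)}\ll X^{1+\eps}/U.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a Schwartz function $\Psi\ge0$ with $\Psi\ge1$ on $[-1,1]$, whose Fourier transform is supported in $[-1,1]$. Let $\nu_n(h)$ be proportional to
\[
\sum_{z_1,z_2\in\Z}\Psi\rb{\frac{U^2h}M}\Psi\rb{\frac{U^2(hn-z_1k^{v_1})}{k^{u_1}}}\Psi\rb{\frac{U^2(hn-z_2k^{v_2})}{k^{u_2}}}.
\]
Poisson summation in $z_1,z_2$ and $h$ gives (i).

The three arguments of $\Psi$ run through a lattice $\Gamma\subseteq\R^3$. A cube of side $1$ contains at most $\abs{\Gamma\cap[-1,1]^3}$ lattice points. So the points outside $[-U,U]^3$ carry a proportion $O(1/U)$ of the total weight. For the remaining points,
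\[
\abs h\le M/U,\qquad hn\equiv e_i\bmod k^{v_i}\quad\text{with }\abs{e_i}\le k^{u_i}/U.
\]
In particular $e_i=0$ if $k^{u_i}<U$. For such $h$ we have $F(y)=F(y-hn)$ unless $y$ is within $2X/U$ of $0$ or $X$, or $\norm{y/k^{u_i}}\le1/U$ for some $i$ with $k^{u_i}\ge U$. There are $O(X/U)$ such $y\in[1,2X]$, and each has $O(X^\eps)$ factorizations $y=mn$.
\end{proof}

\subsection{Short progressions}
We cannot expect $\nu_n*\nu_{n'}$ to be close to uniform. For instance, if $F$ depends on the lowest digits, then almost all shifts are divisible by a large power of $k$. The short blocks at the two ends are there to deal with this. Since $F$ involves only two blocks, there is a $j=j(F)\in\{0,1,2\}$ for which both
\begin{equation}\label{eq:gaps}
[jg,(j+1)g)\quad\text{and}\quad L-3g+[jg,(j+1)g)
\end{equation}
are free.

Put $q_0=Y^9=k^{27b}$, $H=\lfloor M/Y^{14}\rfloor$ and $K=X/k^{3g}$. We choose a random pair $(n,\kappa)$ as follows. First $n$ is uniform in $\cN$. Then $\kappa$ is uniform among the $H$ integers with
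\[
\kappa\cdot(n/d)\equiv1\bmod q_0,\qquad K/n\le\kappa<K/n+q_0H.
\]
A given value of $\kappa$ confines $n$ to one residue class modulo $q_0$ and to an interval of length at most $4N^2q_0H/K$. As $N^2H/K\ge1$ and $\abs\cN\gg N$, we find that
\begin{equation}\label{eq:kappa}
1\le\kappa\le2K/N,\quad\text{and each value of $\kappa$ has probability }O(N/K).
\end{equation}
Let $\sigma_{j,\kappa}$ be the uniform measure on $\{k^{jg}\kappa u:1\le u\le U\}$.

\begin{lemma}\label{le:replace}
Let $n'$ be an independent copy of $n$, and let $j=j(F)$. With probability $1-O(1/Y)$, we have $\abs{\widehat{\nu_n}(\xi)\widehat{\nu_{n'}}(\xi)}\le2\abs{\widehat{\sigma_{j,\kappa}}(\xi)}$ for all $\xi$.
\end{lemma}

\begin{proof}
Put $\rho=4U^2/M$. Call $\theta\in\Theta$ \emph{major} if some arc of length $\rho$ contains $n\theta\bmod1$ for at least $N/Y^3$ integers $n\in[N,2N)$. We claim that in this case
\begin{equation}\label{eq:major}
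\theta\in q_0^{-1}\Z+\vartheta\quad\text{with }\abs\vartheta\le Y^4/X.
\end{equation}
Two of these integers differ by some $q\le2Y^3$, so $\theta=a'/q+\vartheta$ with $a'\in\Z$ and $\abs{q\vartheta}\le\rho$. If $\vartheta\ne0$, each residue class modulo $q$ contains at most $(N\abs\vartheta+2)\cdot2\rho/\abs{q\vartheta}$ of them. Hence $N/Y^3\le2\rho N+4\rho/\abs\vartheta$, which gives the bound for $\vartheta$. There is a free interval $[t,t+12b)$ with $0\le t\le26b$. By \eqref{eq:free},
\[
\norm{k^ta'/q}\le2U^2Y^{-4}+Y^{13}/X<1/q.
\]
So $k^ta'/q$ is an integer, and \eqref{eq:major} follows.

Exclude the pairs $(n,n')$ for which $\norm{n\theta-n'\theta'}\le2U^2/M$ for some $\theta,\theta'\in\Theta$ with $\theta$ not major. They have probability $O(\abs\Theta^2/Y^3)=O(1/Y)$. For any other pair, suppose that $\widehat{\nu_n}(\xi)\widehat{\nu_{n'}}(\xi)\ne0$. By Lemma~\ref{le:nu}(i), $\norm{\xi-n\theta}\le U^2/M$ for a major $\theta$. Since $q_0\mid K$, the choice of $\kappa$ gives
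\[
\kappa n=K+d+e,\qquad q_0\mid e,\qquad\abs e\le2X/Y^5.
\]
We apply \eqref{eq:free} to the two intervals \eqref{eq:gaps}, and use \eqref{eq:major} and \eqref{eq:kappa}. This yields
\[
\norm{\xi k^{jg}\kappa}\le\norm{\theta k^{jg}K}+d\norm{\theta k^{jg}}+k^{2g}\abs{\vartheta e}+\frac{U^2}Mk^{2g}\kappa\ll U^{-2}.
\]
Thus $\widehat{\sigma_{j,\kappa}}(\xi)=1+O(1/U)$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:bilinear}}
Let $\nu_{i,n}$ be the measure that Lemma~\ref{le:nu} attaches to $F_i$. We regard $m\mapsto F_i(mn)$ as a function on $G$, using representatives with $\abs m<p/2$. Let $h_1,\dots,h_s$ be independent with laws $\nu_{i,n}$. By Lemma~\ref{le:nu}(ii), we may replace each $F_i(mn)$ by $F_i((m-h_i)n)$. After the substitution $m=x+h_1+\dots+h_s$, the $i$-th factor does not depend on $h_i$. So \eqref{eq:box} and H\"older's inequality give
\begin{equation}\label{eq:step1}
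\frac1X\sum_{n\in\cN}\Big|\sum_ma(m)\ind_R(mn)\Big|\ll\frac{X^\eps}U+\rb{\E\bx a_{\nu_{1,n},\dots,\nu_{s,n},\sigma_{0,\kappa}}}^{2^{-s-1}}.
\end{equation}
Here we included one more shift, with law $\sigma_{0,\kappa}$ and factor $1$, so that the lists below are never empty.

Let $\kappa_1,\kappa_2,\dots$ be independent copies of $\kappa$. A \emph{pattern} is a nonempty list $\btau$ of measures $\sigma_{j,\kappa_t}$, where the indices $j\in\{0,1,2\}$ and $t$ are fixed and may repeat. Let $\brho$ consist of $\nu_{1,n},\dots,\nu_{r,n}$ and of $u\ge1$ measures of the form $\sigma_{j,\kappa}$. We claim that there are a pattern $\btau$ and a $c>0$ such that
\begin{equation}\label{eq:claim}
\E\bx f_{\brho}\ll\rb{Y^{-1}+\E\bx f_{\btau}}^c\qquad\text{for all $1$-bounded $f$},
\end{equation}
with $1/c$ and the length of $\btau$ bounded in terms of $r$ and $u$.

We use induction on $r$, the case $r=0$ being trivial. Let $\brho_1$ be $\brho$ without $\nu_{r,n}$, and let $\brho_1'$ be an independent copy of $\brho_1$. Lemma~\ref{le:concat}, Lemma~\ref{le:replace} and \eqref{eq:spectral} show that a bounded power of $\E\bx f_{\brho}$ is
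\[
\ll Y^{-1}+\E\bx f_{\brho_2,\brho_1'},\qquad\text{where }\brho_2=(\sigma_{j(F_r),\kappa},\brho_1).
\]
The lists $\brho_2$ and $\brho_1'$ are independent, and the induction hypothesis holds for both. Condition on $\brho_1'$ and $\by\sim\brho_1'$, and apply it to $\Delta_{\by}f$ and $\brho_2$. By \eqref{eq:spectral} and Jensen's inequality, this replaces $\brho_2$ by a pattern that is independent of $\brho_1'$. Then condition on this pattern and replace $\brho_1'$ in the same way. This proves \eqref{eq:claim}.

It remains to estimate $\E\bx a_{\btau}$ for a pattern $\btau=(\sigma_{j_i,\kappa_{t_i}})_{i\le r}$. The quantity $\bx a_{\btau}$ is nonnegative. By \eqref{eq:kappa}, we may therefore take the $\kappa_t$ uniform in $[1,M']$, where $M'=\lceil2K/N\rceil$, at the cost of a constant factor. The expression becomes
\[
\E\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}a\Big(x+\sum_i\omega_iw_i\kappa_{t_i}\Big),\qquad w_i=k^{j_ig}(u_i-u_i'),
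\]
with $x$ uniform in $G$ and $u_i,u_i'$ uniform in $[1,U]$. With probability $1-O(1/U)$, the $2^r$ integers $w_\omega=\sum_i\omega_iw_i$ are distinct. They are then distinct modulo $p$ as well, being smaller than $p/2$ in absolute value.

Fix such $w_i$, and fix the differences $\kappa_t-\kappa_1$. Then $y=\kappa_1$ ranges over an interval, and the product has the form $\prod_\omega a_\omega(x+w_\omega y)$, where each $a_\omega$ is a translate of $a$ or $\overline a$. We expand the indicator function of the interval into characters of $G$, which costs a factor $O((p/M')\log p)$. A character of $y$ can be absorbed into two of the $a_\omega$ as linear phases. The generalized von Neumann inequality~\cite[Lemma~11.4]{TV} then bounds the mean over $x,y\in G$ by the $U^{2^r}$-norm of $a$. As $p/M'\ll k^{3g}\ll U^{12}$, we obtain
\[
\E\bx a_{\btau}\ll U^{-1}+U^{12}(\log X)\norm a_{U^{2^r}[M]}.
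\]
Together with \eqref{eq:step1} and \eqref{eq:claim}, this proves the proposition. All exponents depend only on $J$, and hence only on $\gamma$.\qed

\section{Technical results}\label{sec:technical}

It remains to prove Proposition~\ref{pr:gowers}. The Gowers uniformity of $\mu$ goes back to Green, Tao and Ziegler~\cite{GT,GTZ}, and Leng~\cite{Leng} obtained quasipolynomial bounds. These proofs use the inverse theorem for the Gowers norms, whose known bounds cannot compensate for the $X^\eps$ products in Lemma~\ref{le:grammar}. We lower the order of the norm directly instead, in the spirit of Peluse and Prendiville~\cite{PP}.

In this section $X$ is any large number and $c>0$ is a sufficiently small constant. We write $A\lesssim B$, or $B\gtrsim A$, if $A\ll X^{Cc}B$, where $C$ may depend on $s,D,\gamma$ but not on $c$. The word \emph{many} means a proportion $\gtrsim1$. We fix a prime $p\in[5X,10X]$ and put $G=\Z/p\Z$ and $\widehat G=\frac1p\Z/\Z$.

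\subsection{Approximate polynomials}
Write $\partial_r\beta(n)=\beta(n+r)-\beta(n)$. A \emph{$T$-cube in $E$} is a tuple $(n;r_1,\dots,r_T)$ of integers with $n+\sum_{i\in S}r_i\in E$ for every $S\subseteq\{1,\dots,T\}$. For such a cube we put $\partial_S=\prod_{i\in S}\partial_{r_i}$. A function whose derivative vanishes on many cubes is an approximate polynomial in the sense of Manners~\cite{Manners}. We show that if $\beta$ is such a function, then $n\beta(n)$ can be nearly constant only for trivial reasons.

We need two facts about the inclusion matrix, whose rows and columns are indexed by the $(D+1)$-subsets and the $D$-subsets of $\{1,\dots,T\}$. For $T\ge2D+1$ its columns are linearly independent over $\mathbb Q$ (Gottlieb~\cite{Gottlieb}). Identify a row vector $(v_A)$ with the form $\sum_Av_A\prod_{i\in A}z_i$. Then for $T\ge2D+2$ the left kernel is spanned by the products $\prod_{j=0}^D(z_{a_j}-z_{b_j})$ with distinct indices (Graver and Jurkat~\cite{GJ}).

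\begin{lemma}\label{le:poly}
Let $D\ge0$, and let $MN=X$ with $M,N\ge X^\gamma$. Let $E\subseteq[N,2N)$, $\beta:E\to\widehat G$ and $\phi\in\R$ satisfy
\[
\norm{n\beta(n)-\phi}\le1/M\qquad(n\in E).
\]
Suppose that $\partial_{r_1}\cdots\partial_{r_{D+1}}\beta(n)=0$ for $\gtrsim N^{D+2}$ of the $(D+1)$-cubes in $E$. Then there are $n\in E$ and $1\le q\lesssim1$ with $\norm{q\beta(n)}\lesssim1/X$.
\end{lemma}

\begin{proof}
Call a $T$-cube in $E$ \emph{good} if $\partial_A\beta(n)=0$ whenever $\abs A=D+1$. For $\abs S=D$ put $B(S)=\partial_S\beta(n)$.

\emph{Step 1: for every fixed $T\ge D+1$ there are $\gtrsim N^{T+1}$ good $T$-cubes.}
Suppose that there are $\delta N^{T+1}$ good $T$-cubes, and let $\rho$ be a small constant times $\delta$. Call a value \emph{popular} for $(r_i)_{i\in S}$ if it equals $\partial_S\beta(n')$ for at least $\rho N$ cubes $(n';(r_i)_{i\in S})$ in $E$. There are $O(1/\rho)$ popular values. In a good cube, $\partial_S\beta(n+r_j)=B(S)$ for $j\notin S$. So if $B(S)$ is not popular, then $r_j$ has fewer than $\rho N$ possible values once $n$ and $(r_i)_{i\in S}$ are given. Hence all the $B(S)$ are popular in at least half of the good cubes.

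For these cubes the pair $(\br,B)$ takes $\ll\delta^{-O(1)}N^T$ values. By the Cauchy--Schwarz inequality, there are $\gg\delta^{O(1)}N^{T+2}$ pairs of good cubes $(n;\br)$, $(n';\br)$ with the same $B$. Each pair gives the good $(T+1)$-cube $(n;\br,n'-n)$. Step 1 follows by induction.

\emph{Step 2: generic cubes.}
Take $T_0=\lceil6(D+1)/\gamma\rceil$ and $T=(D+1)T_0$. For a suitable $Z\lesssim1$, there are still $\gtrsim N^{T+1}$ good $T$-cubes with the following properties:
\begin{enumerate}[(a)]
\item $\abs{r_i}\ge N/Z$ and $(r_i,r_j)\le Z$ for all $i\ne j$;
\item no $T_0$ of the $r_i$ satisfy a nontrivial linear relation with integer coefficients of size at most $N^{1/(T_0+1)}$.
\end{enumerate}
Indeed, these fail for a proportion $O(Z^{-1}+N^{-1/(T_0+1)})$ of all $\br\in[-N,N]^T$.

Fix such a cube. The integer relations among any $T_0$ of the $r_i$ form a lattice of rank $T_0-1$ and covolume $O(N)$. By (b) and Minkowski's second theorem, it is spanned over $\mathbb Q$ by relations of length $O(N^{3/(T_0+1)})$. We call these relations short.

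\emph{Step 3: each $B(S)$ is close to a fraction with small denominator.}
The product rule
\[
\partial_A(n\beta(n))=\Big(n+\sum_{i\in A}r_i\Big)\partial_A\beta(n)+\sum_{i\in A}r_i\,\partial_{A\setminus\{i\}}\beta(n)
\]
shows that for $\abs A=D+1$,
\[
(\cM B)(A):=\sum_{i\in A}r_iB(A\setminus\{i\})\equiv e(A)\bmod1,
\]
with a real number $e(A)\ll1/M$. Write $r_S=\prod_{i\in S}r_i$. The integer matrix $\cM$ has the entry $r_A/r_S$ if $S\subset A$, and $0$ otherwise. So it is the inclusion matrix with rescaled rows and columns.

The left kernel of $\cM$ consists of the multilinear forms of degree $D+1$ that are annihilated by $\sum_ir_i\,\partial/\partial z_i$. It is spanned by the products $\prod_{j=0}^D(z_{a_j}/r_{a_j}-z_{b_j}/r_{b_j})$. Given such a product, extend the pairs $\{a_j,b_j\}$ to disjoint sets of size $T_0$. Write the $j$-th factor as a rational combination of short relations on the $j$-th set, and multiply out. This shows that the left kernel is spanned by integer vectors $v$ of length $\ll N^{3(D+1)/(T_0+1)}\le M^{1/2}$.

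For these vectors, $v\cdot e$ is an integer of size $O(M^{-1/2})$, and hence is zero. Therefore $e=\cM B_0$ for a real vector $B_0$. By Gottlieb's theorem and (a),
\[
\abs{B_0(S)}\ll N^D(N/Z)^{-D-1}M^{-1}\lesssim1/X.
\]
The vector $B_1=B-B_0$ satisfies $\cM B_1\equiv0\bmod1$. Fix $S$, let $S'$ be disjoint from $S$ with $\abs{S'}=D+1$, and put $\Omega=S\cup S'$. For $A\subset\Omega$, multiply the equation indexed by $A$ by $r_{\Omega\setminus A}$. We find that the inclusion matrix of $\Omega$ annihilates the vector $(r_{\Omega\setminus S_1}B_1(S_1))_{S_1\subset\Omega}$ modulo $1$. This matrix is square, and its determinant $q_1\ne0$ depends only on $D$. Thus $q_1r_{S'}B_1(S)\equiv0\bmod1$. Using two disjoint choices of $S'$ and (a), we see that $B_1(S)$ has order $\lesssim1$. So $\norm{qB(S)}\lesssim1/X$ for some $q\lesssim1$.

\emph{Step 4: induction on $D$.}
If $D=0$, then $B(\emptyset)=\beta(n)$ and we are done. Let $D\ge1$. Only $\lesssim1$ elements of $\widehat G$ have the property found in Step~3. So there is a value $b_0$ with $\partial_{r_1}\cdots\partial_{r_D}\beta(n)=b_0$ for $\gtrsim N^{D+1}$ of the $D$-cubes in $E$. For fixed $r_1,\dots,r_{D-1}$, let $N_v$ count the $(D-1)$-cubes in $E$ with derivative $v$. Since $\sum_vN_vN_{v+b_0}\le\sum_vN_v^2$, at least as many $D$-cubes have derivative $0$. Hence the hypothesis of the lemma holds with $D-1$ in place of $D$.
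\end{proof}

\subsection{Proof of Proposition~\ref{pr:gowers}}
By the triangle inequality it is enough to treat $f=\mu\ind_{[1,X]}$, for every $X$. The case $s=2$ follows from \eqref{eq:BH} and Parseval's identity. Let $s=d+2\ge3$, assume the proposition for $s-1$, and suppose that $\norm f_{U^s[X]}\ge X^{-c}$. We derive a contradiction for small $c$ and large $X$.

Put $\gamma=2^{-s-4}$ and $V=X^\gamma$. Write $f=f_0+f_1+f_2$ according to the three terms of \eqref{eq:V2}, each restricted to $[1,X]$. The norm of $f_0$ is at most a fixed negative power of $X$, because $f_0$ is supported on $[1,V]$.

\subsubsection{The sum of type I}
We may take $c_0\le2^{-s-1}$. By \eqref{eq:ram} and Lemma~\ref{le:coeff}, we have $f_1=\sum_{q\le V^2}\beta_qc_q$ on $[1,X]$, with $\beta_q\ll X^\eps q^{-1}(q/V)^{c_0}$. Expand $\norm{f_1}_{U^s[X]}^{2^s}$ as a sum over tuples $(\xi_\omega)_{\omega\in\{0,1\}^s}$ of fractions modulo $1$, with reduced denominators $q_\omega\le V^2$.

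Suppose that the linear form $\sum_\omega\xi_\omega(x+\omega\cdot\by)$ is nontrivial modulo $1$. Then one of its coefficients has distance at least $V^{-2^{s+1}}$ from $\Z$. Summing a geometric series shows that all such tuples together contribute $\ll V^{5\cdot2^s}/X\le X^{-1/2}$.

For the other tuples,
\begin{equation}\label{eq:faces}
\sum_{\omega:\,\omega_i=0}\xi_\omega\equiv\sum_{\omega:\,\omega_i=1}\xi_\omega\equiv0\bmod1\qquad(1\le i\le s).
\end{equation}
Let $q$ be the least common multiple of the $q_\omega$. For each prime, the highest power dividing $q$ divides at least two of the $q_\omega$, since $\sum_\omega\xi_\omega\equiv0$. These two vertices differ in some coordinate. So \eqref{eq:faces} determines the components of these two fractions at that prime from those of the others. Hence there are at most $q^{-2}\prod_\omega q_\omega$ tuples with given denominators. Their total contribution is
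\[
\ll X^\eps V^{-2^sc_0}\sum_{q\ge1}\tau(q)^{2^s}q^{2^sc_0-2}\ll X^\eps V^{-2^sc_0},
\]
where $\tau$ is the divisor function. Thus the norm of $f_1$ is also at most a fixed negative power of $X$.

\subsubsection{The sum of type II}
We now work on $G$. By the Gowers--Cauchy--Schwarz inequality and the two bounds above, the Gowers inner product with $f_2$ at one vertex and $f$ at all the others is $\gtrsim1$. For $\bh\in G^d$ put $F_{\bh}(x)=\prod_{\omega\ne0}f(x+\omega\cdot\bh)$, where $\omega\in\{0,1\}^d$. The inner product equals
\[
\E_{\bh}\sum_{\xi\in\widehat G}\widehat{f_2F_{\bh}}(\xi)\,\overline{\widehat{fF_{\bh}}(\xi)}\,\big|\widehat{fF_{\bh}}(\xi)\big|^2.
\]
By Parseval's identity there is a function $\psi:G^d\to\widehat G$ with
\[
\E_{\bh}\big|\widehat{f_2F_{\bh}}(\psi(\bh))\big|\,\big|\widehat{fF_{\bh}}(\psi(\bh))\big|\gtrsim1.
\]
Open the convolution $f_2=\mu_{>V}*(\mu_{>V}*1)$, with variables $m$ and $n$, and bound the second factor by the divisor function. Restrict $n$ to a range $[N,2N)$ with $V\le N\le X/V$, and put $M=X/N$. Then $m$ runs over $(V,X/n]$. Round the upper endpoint down to a sufficiently fine grid with $\lesssim1$ points and use the pigeonhole principle. This gives a single interval $I\subseteq[1,M]$ such that $a=\mu\ind_I$ satisfies
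\[
\E_{n,\bh}\Big|\frac1M\sum_ma(m)F_{\bh}(mn)\e(\psi(\bh)mn)\Big|\,\Big|\E_xf(x)F_{\bh}(x)\e(\psi(\bh)x)\Big|\gtrsim1.
\]

Remove the absolute values by a factor of modulus $1$ that depends on $n$ and $\bh$. For $\bt\in[1,M]^d$, replace
\[
(m,x,\bh)\quad\text{by}\quad\Big(m-\sum_it_i,\ x-n\sum_it_i,\ \bh+n\bt\Big),
\]
and average over $\bt$. In $F_{\bh}(mn)$ and in $F_{\bh}(x)$, the factor indexed by $\omega$ does not depend on $t_i$ when $\omega_i=1$. So the box inequality \eqref{eq:box} removes all these factors. After a change of variables we obtain
\begin{equation}\label{eq:two}
\E_{n,\bh,\by}\Big|\frac1M\sum_m\Delta_{-\by}a(m)\e(\beta mn)\Big|\,\Big|\E_x\Delta_{-n\by}f(x)\e(\beta x)\Big|\gtrsim1.
\end{equation}
Here $\by\in[-M,M]^d$, $\omega\by=(\omega_1y_1,\dots,\omega_dy_d)$ and
\[
\beta=\beta(n,\bh,\by)=\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}\psi(\bh+n\,\omega\by).
\]

Consider the triples $(n,\bh,\by)$ for which both factors in \eqref{eq:two} are $\gtrsim1$. By the large sieve, the first factor confines $n\beta$ to $\lesssim1$ arcs of radius $1/M$, which depend only on $\by$. By Parseval's identity, the second confines $\beta$ to $\lesssim1$ values, which depend only on $n$ and $\by$. Hence for many $\by$ there are a number $\phi$, a set $E\subseteq[N,2N)$ with $\abs E\gtrsim N$, and a function $\beta:E\to\widehat G$, such that for each $n\in E$:
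\begin{enumerate}[(i)]
\item $\norm{n\beta(n)-\phi}\le1/M$;
\item $\abs{\sum_m\Delta_{-\by}a(m)\e(\beta(n)mn)}\gtrsim M$;
\item $\beta(n)=\beta(n,\bh,\by)$ for many $\bh$.
\end{enumerate}

Fix such a $\by$. Detecting (iii) by characters gives
\[
\E_{z\in G}\E_{\bh}\frac1N\sum_n\ind_E(n)\e(z\beta(n))\prod_\omega\e\big(-(-1)^{|\omega|}z\,\psi(\bh+n\,\omega\by)\big)\gtrsim1.
\]
Replace $n$ by $n+\sum_\omega r_\omega$ and $\bh$ by $\bh-\sum_\omega r_\omega\,\omega\by$, and average over $r_\omega\in[1,N]$. The factor indexed by $\omega$ does not depend on $r_\omega$. Apply \eqref{eq:box} and then average over $z$. It follows that the derivative of $\beta$ vanishes on $\gtrsim N^{2^d+1}$ of the $2^d$-cubes in $E$. By (i), Lemma~\ref{le:poly} applies with $D=2^d-1$. So for some $n\in E$, the frequency $\xi=n\beta(n)$ in (ii) satisfies $\norm{q\xi}\lesssim1/M$ with $q\lesssim1$.

Round $\xi$ to a grid of spacing $\gtrsim1/M$ that is fine enough to preserve (ii). Only $\lesssim1$ rounded frequencies can occur, so one of them, say $\xi_0$, serves for many $\by$. Therefore
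\[
M^{d+2}\lesssim\sum_{\by\in\Z^d}\Big|\sum_m\Delta_{\by}a(m)\e(\xi_0m)\Big|^2=\sum_{z\in\Z}\e(-\xi_0z)\sum_{m,\by}\Delta_{\by}\Delta_za(m)\le M^{d+2}\norm a_{U^{d+1}[M]}^{2^{d+1}}.
\]
In the last step we used that the inner sums are nonnegative. Thus $\norm{\mu\ind_I}_{U^{s-1}[M]}\gtrsim1$. Since $M\ge X^\gamma$, this contradicts the induction hypothesis when $c$ is small.\qed

\end{document}
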